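\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ep}{\epsilon}
\newcommand{\lx}{\lessapprox}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\bf Quasi-isometries and large scale quasisymmetric maps of model filiform groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Xie classified the quasiconformal maps of the real and complex model filiform groups of step $n\ge 3$. We extend the classification to maps that are quasisymmetric only above some scale. These are exactly the quasi-isometries, and each of them lies at bounded distance from an automorphism composed with a shear generated by one scalar function. We also find the optimal rate at which such a map is approximated by quasiconformal maps. Modulo automorphisms, the error at distance $r$ from the origin is $r^{n/(2n-1)}$ in the real case and $(r\log r)^{1/n}$ in the complex case.
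\end{abstract}

{\small {\bf Mathematics Subject Classification (2020).} 22E25, 30L10, 20F65, 53C17.}

\section{Introduction}

We determine, up to bounded distance, all quasi-isometries of the higher real and complex model filiform groups. In fact we assume only that the quasisymmetry inequality holds above some scale. The maps need not be continuous, injective or surjective.

Throughout, $K$ is $\R$ or $\C$ and $n\ge 3$. Let $A=K^n$ with basis $e_1,\dots,e_n$, and define a $K$-linear map $N$ by $Ne_j=e_{j+1}$ for $j<n$ and $Ne_n=0$. The $n$-step model filiform group $G=F^n_K$ is $K\times A$ with the product
$$(x,v)(x',v')=(x+x',\,v+e^{xN}v').$$
Its Lie algebra is $Ke_0\oplus A$, with $[e_0,v]=Nv$. The standard inner product on the first layer $Ke_0\oplus Ke_1$ gives a Carnot metric $d$. We write $o$ for the identity and $\|g\|=d(o,g)$.

Let $\partial=\partial/\partial x$, with $v$ held fixed. When $K=\C$ this is the Wirtinger derivative, and $\bar\partial=\partial/\partial\bar x$. A function $\psi:G\to K$ generates the \emph{shear}
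\begin{equation}\label{shear}
S_\psi(g)=g\cdot(0,u(g)),\qquad u=\sum_{j=1}^n\big((-\partial)^{n-j}\psi\big)e_j .
\end{equation}
Call a map \emph{standard} if it is a finite composition of left translations, graded automorphisms and, when $K=\R$, shears $S_\psi$ where $\psi$ depends only on $x$ and $\psi^{(n-1)}$ is Lipschitz. Up to left translations, these shears are the maps $F_h$ of \cite{X1}. Xie \cite[Theorems 1.1 and 1.2]{X1} proved that the quasiconformal homeomorphisms of $G$ are exactly the standard maps. The smooth real case is due to Warhurst \cite{W}.

Let $\eta$ be a homeomorphism of $[0,\infty)$ and let $\ep>0$. A nonconstant map $F:G\to G$ is \emph{$\eta$-quasisymmetric above scale $\ep$} if
\begin{equation}\label{qs}
d(F(p),F(q))\le \eta\Big(\frac{d(p,q)}{d(p,q')}\Big)\,d(F(p),F(q'))
\quad\text{whenever } d(p,q),\,d(p,q')\ge\ep .
\end{equation}
This class contains the quasiconformal maps and the quasi-isometric embeddings. It also contains every quasisymmetric embedding of a lattice into $G$, composed with a nearest point projection to the lattice.

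A smooth function $\psi:G\to K$ is \emph{admissible} if for some constant $H$:
\begin{itemize}
\item[(A1)] $|\partial^n\psi|\le H$, and if $K=\C$ then also $|\bar\partial\partial^k\psi|\le H$ for $0\le k<n$;
\item[(A2)] $|\psi(g\cdot(0,te_j))-\psi(g)|\le H(1+|t|)^{n/(n+j-1)}$ for $g\in G$, $t\in K$ and $1\le j\le n$.
\end{itemize}

\begin{theorem}\label{thA}
Let $n\ge3$. The following are equivalent for a map $F:F^n_K\to F^n_K$:
\begin{itemize}
\item[(1)] $F$ is quasisymmetric above some scale;
\item[(2)] $F$ is a quasi-isometry;
\item[(3)] $F$ is at bounded distance from $\Phi\circ S_\psi$, where $\Phi$ is an automorphism of the real Lie group $F^n_K$ and $\psi$ is admissible.
\end{itemize}
In this case the first coordinate of $F(x,v)$ is at bounded distance from $ax$ or from $a\bar x$, for some $a\ne0$.
\end{theorem}

Unlike in Xie's theorem, $\psi$ may depend on all the variables and $\Phi$ need not be graded. The next result measures exactly how far this takes us from the quasiconformal maps. Set
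$$\omega(r)=r^{n/(2n-1)}\ \text{ if }K=\R,\qquad \omega(r)=(r\log r)^{1/n}\ \text{ if }K=\C .$$

\begin{theorem}\label{thB}
Let $n\ge 3$, let $F:F^n_K\to F^n_K$ be $\eta$-quasisymmetric above scale $\ep$, and put $\ell=d(F(o),F(\ep,0))$. There are standard maps $F_0,F_1$ and an automorphism $\Phi$ such that for all $g$, with $r=2+\|g\|/\ep$,
\begin{align}
d(F(g),\Phi(F_0(g)))&\le C\ell\,\omega(r),\label{rate1}\\
d(F(g),F_1(g))&\le C\ell\,\max\{\omega(r),r^{(n-2)/n}\}.\label{rate2}
\end{align}
Here $C$ depends only on $n$ and $\eta$. Both rates are optimal for every $n\ge3$ and both fields: for each of the two estimates there is a quasi-isometry for which no choice of approximating maps makes the left side $o$ of the right side as $\|g\|\to\infty$.
\end{theorem}

Xie's classification is the limiting case $\ep\to0$ of (\ref{rate2}). We use it as an input and do not give a new proof of it. The restriction $n\geq 3$ matters: the radial stretch maps \cite{BFP} of the Heisenberg group $F^2_\R$ are quasiconformal but are not quasi-isometries.

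Since \cite{X1}, rigidity of quasiconformal maps has been proved in many other Carnot groups. Le Donne and Xie \cite{LX} showed that these maps are biLipschitz when the first layer is reducible. Kleiner, M\"uller and Xie \cite{KMX} did so for all nonrigid groups other than the Euclidean and Heisenberg groups. For smooth maps of rigid groups see Cowling and Ottazzi \cite{CO}. These theorems need control at arbitrarily small scales, so they apply to a quasi-isometry only after passing to asymptotic cones. On the large scale side, the theorems of Pansu \cite{P}, Shalom \cite{Sh} and Sauer \cite{Sa}, and the recent work \cite{MST}, extract algebraic data from a quasi-isometry by rescaling or averaging. They do not determine it up to bounded distance. We know of no earlier classification of the quasi-isometries of a nonabelian nilpotent Lie group.

In \cite{X2} Xie constructed quasi-isometries of nilpotent Lie groups that are not at bounded distance from affine maps. He asked \cite[Question 4.2]{X2} whether every quasi-isometry coarsely permutes the cosets of each term of the lower central series, when the asymptotic cone has no Heisenberg factor. Our shears show that the answer is no for every $F^n_\R$ with $n\ge3$; see Subsection \ref{sharp}.

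The main step is to show that the cosets of $A$ are coarsely preserved. This is analogous to the height respecting property for solvable groups of exponential growth \cite{FM}, \cite{EFW}, and the idea of comparing the metrics on different cosets through a single map of $A$ comes from Farb and Mosher \cite{FM}. We rescale by the automorphisms $(x,v)\mapsto(x,\tau v)$, which are far from being similarities. The limit is a map of $A$ that obeys a Liouville type theorem. This gives subpolynomial error bounds, and a Littlewood--Paley argument makes the errors bounded.

Section \ref{prelim} fixes notation and records what we need from \cite{X1}. In Section \ref{sqi} we show that large scale quasisymmetric maps are quasi-isometries. Theorem \ref{thA} is proved in Section \ref{sform} and Theorem \ref{thB} in Section \ref{sapprox}.

\section{Preliminaries}\label{prelim}

The letters $C$ and $c_0$ denote positive constants, which may change from line to line. They depend only on $n$, $\eta$ and the constants in the hypotheses at hand. We write $P\approx Q$ if $Q/C\le P\le CQ$. Euclidean and operator norms are denoted by $|\cdot|$. Unless we say otherwise, linear maps are real linear, and polynomials in $x\in K$ are polynomials in the real coordinates of $x$. A \emph{similarity of $K$} is a map $x\mapsto ax$ or $x\mapsto a\bar x$ with $a\neq0$.

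\subsection{The model filiform groups}

Lebesgue measure on $K\times A$ is a Haar measure. We have $(x,v)(s,0)=(x+s,v)$, so $\partial$ and $\bar\partial$ are left invariant. Also
\begin{equation}\label{diff}
(x,v)^{-1}(x',v')=(x'-x,\ e^{-xN}(v'-v)).
\end{equation}
For $a\in K\setminus\{0\}$ put $\delta_av=(av_1,a^2v_2,\dots,a^nv_n)$ and $\delta_a(x,v)=(ax,\delta_av)$. Then $\delta_ae^{xN}=e^{axN}\delta_a$, and $\delta_a$ is a graded automorphism that multiplies distances by $|a|$. Complex conjugation is an isometric graded automorphism. We shall also use
$$D_r=r^{n-1}\delta_r:A\to A\quad(r>0),\qquad \gamma(s)=e^{sN}e_1\quad(s\in K).$$

The function $\|v\|=\max_j|v_j|^{1/j}$ is subadditive on $A$. By homogeneity,
$$\|(x,v)\|\approx|x|+\|v\|\approx\|(x,0)(0,v)\|.$$
Moreover $\|(x,0)\|=\|(0,xe_1)\|=|x|$, and the cosets $\{x\}\times A$ and $\{x'\}\times A$ are at distance $|x-x'|$.

\begin{theorem}[Xie \cite{X1}]\label{xie}
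Every quasisymmetric homeomorphism of $G$ is standard. After precomposing with complex conjugation if necessary, a standard map has the form
\begin{equation}\label{std}
(x,v)\mapsto(ax+b,\ c\,e^{bN}\delta_av+U(x)),\qquad a,c\in K\setminus\{0\},\quad b\in K,\quad U:K\to A .
\end{equation}
\end{theorem}

The second sentence follows from the lists of graded automorphisms in \cite[Subsections 3.1 and 5.1]{X1}, since the form (\ref{std}) is preserved under composition.

\subsection{Large scale quasisymmetric maps}

Let $F$ satisfy (\ref{qs}). Since $F$ is nonconstant, points at distance at least $\ep$ have distinct images. We always write $F=(\xi,V)$ with $\xi:G\to K$ and $V:G\to A$. For $r\ge\ep$ put
$$\ell(g,r)=\ell_F(g,r)=d\big(F(g),F(g\cdot(r,0))\big).$$
Then
\begin{align}
\ell(g,r)/\eta(1/t)\le d(F(g),F(p))\le\eta(t)\,\ell(g,r)&\qquad\text{if }d(g,p)=tr\ge\ep,\label{l1}\\
d(F(g),F(p))\le C\ell(g,r),\quad \ell(p,r)\approx\ell(g,r)&\qquad\text{if }d(g,p)\le r.\label{l2}
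\end{align}
To see (\ref{l2}), take $q$ with $d(g,q)=2r$. By (\ref{qs}), the numbers $\ell(g,r)$, $d(F(g),F(q))$, $d(F(p),F(q))$ and $\ell(p,r)$ are comparable.

Let $\pi$ be a Borel map from $G$ to a maximal $\ep$-separated subset with $d(\pi(g),g)\le\ep$. Then $F\circ\pi$ is Borel and is $\eta(3\,\cdot)$-quasisymmetric above scale $4\ep$. Also $\ell_{F\circ\pi}(g,4\ep)\approx\ell_F(g,\ep)$ and $d(F(g),F(\pi(g)))\le C\ell_F(g,\ep)$. So it is enough to treat Borel maps.

For $0<\ep\le1$, let $\Q(\ep)$ be the set of Borel maps that are $\eta$-quasisymmetric above scale $\ep$ and satisfy $F(o)=o$ and $\ell(o,1)=1$. If a Borel map $F$ satisfies (\ref{qs}) and $r\ge\ep$, then
$$F_{g,r}(p)=\delta_{\ell(g,r)}^{-1}\big(F(g)^{-1}F(g\,\delta_rp)\big)$$
defines an element of $\Q(\ep/r)$.

\subsection{Rescaling}

Put $L=2\eta(1)^2$.

\begin{lemma}\label{compact}
If $F_k\in\Q(\ep_k)$ and $\ep_k\to0$, then a subsequence converges locally uniformly to an $(L/2)$-biLipschitz standard map. Consequently, given $R\ge1$, the following hold for all small $\ep$ and all $F\in\Q(\ep)$:
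\begin{itemize}
\item[(1)] $r/L\le\ell(g,r)\le Lr$ for $\|g\|\le R$ and $1/R\le r\le R$;
\item[(2)] there is a similarity $\alpha$ of $K$ with $1/L\le|\alpha|\le L$ such that $|\xi(x,v)-\alpha x|\le1/R$ for $\|(x,v)\|\le R$;
\item[(3)] $|V_1(0,e_1)|\ge1/L$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{l1}) and (\ref{l2}), we have $d(F_k(p),F_k(q))\le C_R\,\eta(r)$ whenever $\|p\|\le R$, $d(p,q)\le r$ and $r\ge\ep_k$. The Arzel\`a--Ascoli argument gives a subsequence that converges locally uniformly to a continuous map. The limit is nonconstant and satisfies (\ref{qs}) at all scales, so it is injective and proper. By invariance of domain it is a quasisymmetric homeomorphism. Hence it is standard.

By (\ref{std}), the limit multiplies distances in all cosets of the center by one constant. By quasisymmetry it multiplies every distance by this constant, up to a factor $\eta(1)$. The normalization now shows that it is $\eta(1)^2$-biLipschitz. In (\ref{std}) we have $b=0$ and $U(0)=0$. Looking at distances between cosets of $A$, and at the image of $(0,e_1)$, we find that $|a|$ and $|ca|$ lie in $[2/L,L/2]$. Statements (1)--(3) follow by contradiction.
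\end{proof}

\begin{lemma}\label{slow}
For $F\in\Q(1)$, $\sigma>0$, $g\in G$ and $r\ge1$,
$$C_\sigma^{-1}r^{1-\sigma}\le\frac{\ell(g,r)}{\ell(g,1)}\le C_\sigma r^{1+\sigma},\qquad \ell(g,1)^{\pm1}\le C_\sigma(1+\|g\|)^{\sigma}.$$
\end{lemma}

\begin{proof}
Choose $R$ with $R^\sigma\ge L$. Lemma \ref{compact}(1), applied to $F_{g,r}$, gives $R/L\le\ell(g,Rr)/\ell(g,r)\le RL$ for $r\ge r_0(\sigma)$. Iterating and using (\ref{l1}) gives the first claim. The second follows from the first, with $\sigma/2$ in place of $\sigma$, because $\ell(g,r)\approx\ell(o,r)$ for $r=1+\|g\|$.
\end{proof}

\section{Large scale quasisymmetric maps are quasi-isometries}\label{sqi}

In this section we show that $\xi$ varies subpolynomially along the cosets of $A$, and deduce that $F$ is a quasi-isometry.

\subsection{A Liouville type lemma}

For $n=3$ and $K=\R$, the vectors $\gamma(s)$ lie on the light cone $v_2^2=2v_1v_3$, and the following lemma is a relative of Liouville's theorem for Minkowski space.

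\begin{lemma}\label{liouville}
Let $\phi:A\to A$ be locally Lipschitz and let $a:A\to K\setminus\{0\}$ be continuous. Suppose that for a.e.\ $v$, the derivative $M=D\phi(v)$ and the number $a=a(v)$ satisfy
\begin{equation}\label{comm}
M\circ xN=axN\circ M\qquad\text{for all }x\in K,
\end{equation}
and that there is $b\in K$ such that
\begin{equation}\label{Pb}
P=\delta_{|a|}^{-1}e^{-bN}M\ \text{ is invertible and }\ |P|,\ |P^{-1}|\le C.
\end{equation}
Then $a$ is constant. Moreover there is $b_0\in K$ such that, for a.e.\ $v$, every $b$ as in (\ref{Pb}) satisfies $|b-b_0|\le C|a|$.
\end{lemma}

\begin{proof}
By (\ref{comm}), for $t\in K$ and $1\le j<n$,
\begin{equation}\label{Mform}
M(te_{j+1})=ta^jN^jMe_1,\qquad M(te_1)-tMe_1\in Ke_n .
\end{equation}
The second relation holds because $aNM(te_1)=M(te_2)=taNMe_1$. Let $p,q$ be the first two coordinates of $Me_1$, and write $(y,z,w)=(v_1,v_2,v_3)$. Since $n\ge3$, we have a.e.
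$$d\phi_1=p\,dy,\qquad d\phi_2=q\,dy+ap\,dz,\qquad d\phi_3=m(dy)+aq\,dz+a^2p\,dw,$$
where $m=m_v:K\to K$ is real linear. The map $P$ induces multiplication by $p/|a|$ on $A/NA$. Thus (\ref{Pb}) gives $|p|\approx|a|$, $|q-bp|\le C|a|^2$ and $|m-bq+b^2p/2|\le C|a|^3$. Therefore
\begin{equation}\label{mq}
\Big|b-\frac qp\Big|\le C|a|,\qquad \Big|m-\frac{q^2}{2p}\Big|\le C|a|^3 .
\end{equation}
It suffices to show that $a$, $p$ and $q$ are constant a.e.

The functions $\phi_1$ and $p$ depend only on $y$. The functions $\phi_2$, $q$ and $a$ depend only on $(y,z)$. Hence $\phi_3=\mu(y,z)w+\chi(y,z)$, where $\mu$ and $\chi$ are locally Lipschitz and $\mu=a^2p$ a.e. For a.e.\ $(y,z)$, the derivatives $m$ and $aq$ of $\phi_3$ in $y$ and $z$ are essentially bounded in $w$, by (\ref{mq}). So $\mu$ is a nonzero constant. It follows that $|a|^3\approx|\mu|$, and that $a^2$ depends only on $y$. By continuity so does $a$.

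Now $\phi_2=k(y)z+h(y)$, where $k=ap=\mu/a$ and $h$ are locally Lipschitz. Their derivatives are $K$-linear a.e., so they are holomorphic if $K=\C$. Put $\nu=k'/k$. Then $q=k'z+h'$, and for a.e.\ $y$,
$$\chi(y,z)=\tfrac12\mu\nu z^2+ah'z+\chi(y,0),\qquad
\frac{q^2}{2p}=\tfrac12\mu\nu^2z^2+\frac{k'h'}{p}z+\frac{h'^2}{2p}.$$
The first formula shows that $\nu$ and $ah'$ agree a.e.\ with locally Lipschitz functions. By (\ref{mq}), the difference between the $y$-derivative of $\chi$ and $q^2/2p$ is bounded in $z$. Comparing the coefficients of $z^2$ gives $\nu'=\nu^2$ on all of $K$. A nonzero solution of this equation has a pole, so $\nu=0$. Hence $k$, $a$ and $p$ are constant. Comparing the coefficients of $z$ then gives $(ah')'=0$, so $q$ is constant.
\end{proof}

\subsection{Oscillation along the cosets of $A$}

Put $B=2L^4$. Call a pair $(\ep,\tau)$ \emph{good} if every $F\in\Q(\ep)$ satisfies
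$$|\xi(0,w)|\le1\quad\text{and}\quad 1/B\le\ell((0,w),1)\le B\qquad\text{for }|w|\le\tau .$$
By Lemma \ref{compact}, for each $\tau$ the pair $(\ep,\tau)$ is good when $\ep$ is small.

Suppose $(\ep,\tau)$ is good and $F\in\Q(\ep)$. Let $g'=g\cdot(0,w)$ with $|w|\le\tau$. Applying the definition to $F_{g,1}$ gives
\begin{equation}\label{g1}
|\xi(g')-\xi(g)|\le\ell(g,1),\qquad 1/B\le\ell(g',1)/\ell(g,1)\le B .
\end{equation}
We also have
\begin{equation}\label{g2}
\big|\delta_{\ell(g,1)}^{-1}e^{-\xi(g)N}(V(g')-V(g))\big|\le C(1+|w|).
\end{equation}
For $|w|\le1$ this follows from (\ref{diff}), (\ref{l1}) and (\ref{l2}). In general, cut the segment from $g$ to $g'$ into at most $1+|w|$ such steps and add. The change of base point costs only a bounded factor, by (\ref{g1}) and the identity $\delta_\ell^{-1}e^{bN}\delta_\ell=e^{(b/\ell)N}$.

The point of the next lemma is that its bounds do not depend on $\Lambda$.

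\begin{lemma}\label{key}
There is $C_1=C_1(n,\eta)$ with the following property. For every $\Lambda\ge1$ there is $\tau_0\ge1$ such that, if $(\ep,\tau)$ is good, $\tau\ge\tau_0$ and $\ep\le1/\tau_0$, then every $F\in\Q(\ep)$ satisfies
$$|\xi(0,w)|\le C_1\quad\text{and}\quad \frac1{2L^2}\le\ell((0,w),1)\le2L^2\qquad\text{for }|w|\le\Lambda\tau .$$
\end{lemma}

\begin{proof}
Let $(\ep_k,\tau_k)$ be good pairs with $\ep_k\to0$ and $\tau_k\to\infty$, and let $F_k=(\xi_k,V_k)\in\Q(\ep_k)$. It suffices to prove the conclusion along a subsequence, with $C_1$ depending only on $n$ and $\eta$. Put
$$b_k(v)=\xi_k(0,\tau_kv),\qquad l_k(v)=\ell_{F_k}((0,\tau_kv),1),\qquad \phi_k(v)=\tau_k^{-1}V_k(0,\tau_kv).$$
By (\ref{g1}), the functions $b_k$ and $l_k^{\pm1}$ are bounded on compact sets, uniformly in $k$. By (\ref{g2}) we may assume that $\phi_k$ converges locally uniformly to a locally Lipschitz map $\phi$. For fixed $x$ and $v$, the difference $V_k(x,\tau_kv)-V_k(0,\tau_kv)$ is bounded in $k$, by (\ref{diff}). Hence
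\begin{equation}\label{samelimit}
\tau_k^{-1}V_k(x,\tau_kv)\to\phi(v)\qquad\text{for every }x\in K .
\end{equation}

\emph{The function $a$.} Apply Lemma \ref{compact} to $(F_k)_{g,1}$ with $g=(0,\tau_kv)$. We get numbers $R_k\to\infty$, independent of $v$, and similarities $\alpha_k(v)$ with $1/L\le|\alpha_k(v)|/l_k(v)\le L$, such that for $|x|\le R_k$,
\begin{equation}\label{g3}
|\xi_k(x,\tau_kv)-b_k(v)-\alpha_k(v)x|\le l_k(v)/R_k,\qquad \ell_{F_k}((x,\tau_kv),1)\approx l_k(v).
\end{equation}
Fix $R$, and let $v'$ be so close to $v$ that $|e^{-xN}(v'-v)|\le1$ for $|x|\le R$. Use (\ref{g1}) on the cosets $\{0\}\times A$ and $\{x\}\times A$, together with (\ref{g3}). Once $R_k\ge R$, this gives
$$|\alpha_k(v')-\alpha_k(v)|\le C\,l_k(v)/R.$$
So we may assume that $\alpha_k$ converges locally uniformly to a continuous family of similarities $\alpha(v)$. When $K=\C$, these are all complex linear or all antilinear. Replacing $F_k$ by its complex conjugate if necessary, we have $\alpha(v)x=a(v)x$ with $a:A\to K\setminus\{0\}$ continuous.

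\emph{Upper bound for the derivative.} Let $\phi$ be differentiable at $v$, with derivative $M$. Put $a=a(v)$ and let $b$ be any limit point of the sequence $b_k(v)$. Fix $x\in K$ and apply (\ref{g2}) to the points $(x,\tau_kv)$ and $(x,\tau_kv')$. Divide by $\tau_k$ and pass to the limit, using (\ref{samelimit}) and (\ref{g3}). For $v'$ near $v$ we obtain
$$\big|\delta_{|a|}^{-1}e^{-(ax+b)N}(\phi(v')-\phi(v))\big|\le C|e^{-xN}(v'-v)|.$$
Hence $|\delta_{|a|}^{-1}e^{-bN}e^{-axN}Me^{xN}|\le C$ for all $x\in K$. A bounded polynomial is constant, so $e^{-axN}Me^{xN}=M$. This gives (\ref{comm}). Taking $x=0$ shows that $P=\delta_{|a|}^{-1}e^{-bN}M$ satisfies $|P|\le C$.

\emph{Lower bound for the derivative.} Let $E\subset A$ be a closed Euclidean ball about $v$ of radius at most $1$. A maximal $1$-separated subset of $(\{0\}\times\tau_kE,d)$ has at least $c_0\vol(\tau_kE)$ points. For large $k$, by (\ref{l1}) and (\ref{g1}), the Carnot balls of radius $c_0|a|$ about the images of these points are disjoint. Each ball has measure at least $c_0|a|^{\dim_\R K}\det\delta_{|a|}$, where determinants are taken on the real vector space $A$.

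A point $(x,w)$ of one of these balls satisfies $|x-b_k(v)|\le C|a|$, and the Euclidean distance from $w$ to $\tau_k\phi_k(E)$ is bounded independently of $k$. Compare measures and let $k\to\infty$. Since $\phi(E)$ is compact, we get
$$\vol\phi(E)\ge c_0\det\delta_{|a|}\cdot\vol E .$$
Shrinking $E$ to $v$ gives $|\det P|\ge c_0$. Thus (\ref{Pb}) holds.

\emph{Conclusion.} By Lemma \ref{liouville}, $a$ is constant. Since $l_k(0)=1$, we have $1/L\le|a|\le L$. So for large $k$ we have $1/(2L^2)\le l_k\le2L^2$ on the ball $\{|v|\le\Lambda\}$. The same lemma gives $\limsup_k|b_k(v)-b_0|\le C$ for a.e.\ $v$. Choose finitely many such points that are $1$-dense in this ball. By (\ref{g1}), $|b_k-b_0|\le C$ on the whole ball for large $k$. As $b_k(0)=0$, the lemma follows.
\end{proof}

\begin{lemma}\label{subpoly}
For $F\in\Q(1)$ and $\sigma>0$ we have $|\xi(0,w)|\le C_\sigma(1+|w|)^\sigma$.
\end{lemma}

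\begin{proof}
Put $R=\max\{2,LC_1\}$. Fix $m\ge1$ and let $\Lambda=R^{n+m}$. Suppose $(\ep,\tau)$ is as in Lemma \ref{key}, with $\ep$ so small that Lemma \ref{compact} holds for this $R$. We claim that $(\ep/R,R^m\tau)$ is good.

Let $\hat F=(\hat\xi,\hat V)\in\Q(\ep/R)$. Put $F=\hat F_{o,1/R}\in\Q(\ep)$ and $l=\ell_{\hat F}(o,1/R)$, so that $1/L\le Rl\le L$. Let $|w|\le R^m\tau$ and $g=(0,\delta_Rw)$. Then $|\delta_Rw|\le\Lambda\tau$, so $|\hat\xi(0,w)|=l\,|\xi(g)|\le LC_1/R\le1$. Also
$$\ell_{\hat F}((0,w),1)=Rl\cdot\frac{\ell_F(g,R)}{R\,\ell_F(g,1)}\cdot\ell_F(g,1)\in[1/B,B],$$
by Lemma \ref{compact}(1) for $F_{g,1}$ and Lemma \ref{key}. This proves the claim.

By induction there is $\ep_0=\ep_0(m)$ such that $(\ep_0R^{-k},R^{mk})$ is good for all $k\ge0$. Now let $F\in\Q(1)$, and apply this to $F_{o,r}$ with $r=R^k/\ep_0$. For $|w|\le R^{mk}$ we get $|\xi(0,w)|\le\ell(o,r)\le Cr^2$. Hence $|\xi(0,w)|\le C_m(1+|w|)^{2/m}$.
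\end{proof}

\subsection{Large scale quasisymmetric implies quasi-isometric}

We write $P\lx Q$ if $P\le C_\sigma\Omega^\sigma Q$ for every $\sigma>0$. Here $\Omega$ is $2$ plus the sum of the Euclidean norms of the variables $x,v,v'$ that occur.

Let $F\in\Q(1)$, and put $\beta(x)=\xi(x,0)$ and $\phi(v)=V(0,v)$. Lemma \ref{slow}, and Lemma \ref{subpoly} applied to $F_{(x,0),1}$, give
\begin{equation}\label{beta}
|\beta(x)|\lx1+|x|,\qquad|\xi(x,v)-\beta(x)|\lx1 .
\end{equation}
It follows that
\begin{equation}\label{three}
|e^{-\beta(x)N}(\phi(v')-\phi(v))|\lx|e^{-xN}(v'-v)|+(1+|x|)^n .
\end{equation}
Indeed, pass from $(0,v)$ to $(x,v)$, then to $(x,v')$, then to $(0,v')$. The first and last moves displace the image by a distance $\lx1+|x|$. By (\ref{diff}) and (\ref{beta}), they change $e^{-\beta(x)N}V$ by $\lx(1+|x|)^n$. The middle move consists of at most $1+|e^{-xN}(v'-v)|$ steps of bounded length, and each step changes $e^{-\beta(x)N}V$ by $\lx1$.

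\begin{lemma}\label{qi}
Let $F\in\Q(1)$. There is a similarity $\alpha$ of $K$ with $|\alpha|\approx1$ and $|\xi(x,v)-\alpha x|\lx1$. Moreover $d(F(p),F(q))\approx d(p,q)$ whenever $d(p,q)\ge1$, and $F$ is a quasi-isometry.
\end{lemma}

\begin{proof}
Let $R$ be a large power of $2$, and put $s=R^{4n}$. In the estimates involving $R$, all variables are bounded by a fixed power of $R$, and $\lx$ allows a factor $C_\sigma R^\sigma$.

Let $\tilde\phi$ be a Euclidean mollification of $\phi$ at scale $s$. By (\ref{three}) with $x=0$, we have $|\tilde\phi-\phi|\lx s$ and $|D^2\tilde\phi|\lx1/s$ on $\{|v|\le2s^2\}$. Let $|x|\le R$ and $|v|\le s^2$. Averaging (\ref{three}) gives
$$\big|e^{-\beta(x)N}\big(\tilde\phi(v+R^n\gamma(x))-\tilde\phi(v)\big)\big|\lx R^n .$$
After multiplication by $e^{-\beta(x)N}$, the second order Taylor remainder is $\lx R^{n-1}R^{4n-2}/s\le R^n$. So $|e^{-\beta(x)N}D\tilde\phi(v)\gamma(x)|\lx1$.

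Let $M$ be the average of $D\tilde\phi$ over the segment from $0$ to $s^2e_1$. Let $p(x)$ and $q(x)$ be the first two coordinates of $M\gamma(x)$. These are polynomials of degree less than $n$, and for $|x|\le R$,
$$|p(x)|\lx1,\qquad|q(x)-\beta(x)p(x)|\lx1,\qquad|q(x)|\lx R .$$
We have $p(0)=s^{-2}(\tilde\phi_1(s^2e_1)-\tilde\phi_1(0))$, and $|\phi_1(s^2e_1)|\ge\ell(o,s^2)/L$ by Lemma \ref{compact}(3). So $1/|p(0)|\lx1$ by Lemma \ref{slow}. The coefficients of degree $k$ of $p$ and $q$ are $\lx R^{-k}$ and $\lx R^{1-k}$ respectively, and $|q(0)|\lx1$. For $|x|\le\sqrt R$ we therefore have $|p(x)-p(0)|\lx R^{-1/2}$ and $|q(x)-Dq(0)x|\lx1$. Thus the linear map $\alpha_R=p(0)^{-1}Dq(0)$ satisfies
$$|\beta(x)-\alpha_Rx|\lx1\qquad\text{for }|x|\le\sqrt R .$$
In particular $|\alpha_R-\alpha_{2R}|\lx R^{-1/2}$. So $\alpha_R$ converges to a linear map $\alpha$ with $|\alpha_R-\alpha|\lx R^{-1/2}$. Choosing $R\approx1+|x|^2$ and using (\ref{beta}), we obtain $|\xi(x,v)-\alpha x|\lx1$.

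By this estimate, Lemma \ref{slow}, and Lemma \ref{compact}(2) for $F_{o,r}$, the distance from $r\alpha/\ell(o,r)$ to the set of similarities with norm in $[1/L,L]$ tends to $0$ as $r\to\infty$, uniformly in $F$. Hence $\alpha$ is a similarity, and $\ell(o,r)\approx|\alpha|r$ for $r\ge r_0(n,\eta)$. Taking $r=r_0$ gives $|\alpha|\approx1$. So $\ell(o,r)\approx r$ for all $r\ge1$.

Applied to $F_{g,1}$, this says that $\ell(g,r)\approx r\,\ell(g,1)$. Since $\ell(g,r)\approx\ell(o,r)$ for $r=1+\|g\|$, we get $\ell(g,1)\approx1$. The distance estimate follows from (\ref{l1}).

Finally, suppose there are points $q_k$ at distance $r_k\to\infty$ from $F(G)$. Choose $g_k$ with $d(F(g_k),q_k)\le2r_k$. Then no subsequential limit of $F_{g_k,r_k}$ is surjective, contrary to Lemma \ref{compact}.
\end{proof}

\section{Quasi-isometries have special forms}\label{sform}

In this section we remove the subpolynomial errors and prove Theorem \ref{thA}.

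\subsection{A linear estimate}

The first lemma is a weighted form of the usual Littlewood--Paley description of anisotropic H\"older spaces. Fourier transforms are functions on the real dual $A^*$ of $A$.

\begin{lemma}\label{LP}
Let $1\le m\le m_1<\dots<m_n\le2n$ be integers, let $E_rv=(r^{m_j}v_j)_j$, and let $0\le\sigma\le1/(4n)$. Let $f:A\to K$ be Borel, with $|f(v')-f(v)|\le C(1+|v|)^\sigma$ for $|v'-v|\le1$. Suppose each nonzero $\zeta\in A^*$ has a neighborhood $W$ such that, whenever $\hat\kappa\in C_c^\infty(W)$,
\begin{equation}\label{LPh}
|((f\circ E_r)*\kappa)(v)|\le C_\kappa\,r^{m+2n\sigma}(1+|v|)^\sigma\qquad(r\ge1,\ v\in A).
\end{equation}
Then there is a linear map $\lambda:A\to K$ with $|\lambda|\le C$ such that
$$|f(v)-f(0)-\lambda v|\le Cr^{m+2n\sigma}\qquad\text{whenever }r\ge1\text{ and }|E_r^{-1}v|\le1 .$$
\end{lemma}

\begin{proof}
We may restrict $r$ to powers of $2$. Fix a real Schwartz function $\chi$ such that $\hat\chi$ has compact support and equals $1$ near $0$. Put
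$$\chi_r=\frac{\chi\circ E_r^{-1}}{\det E_r},\qquad f_r=f*\chi_r,\qquad \rho_r(v)=r^{2n\sigma}(1+|E_r^{-1}v|)^\sigma .$$
The weight $\rho_r$ is nondecreasing in $r$, and $r^{-1/2}\rho_r$ is nonincreasing. By a partition of unity, (\ref{LPh}) holds for $\chi_1-\chi_2$ and its derivatives. Writing $\nabla_j$ for the real derivative in $v_j$, we get
$$|f_r-f_{2r}|\le Cr^m\rho_r,\qquad|\nabla_j(f_r-f_{2r})|\le Cr^{m-m_j}\rho_r .$$
The first assumption on $f$ gives $|f-f_1|\le C\rho_1$, and so $|f-f_r|\le Cr^m\rho_r$. It also gives $|Df_r|\le C\rho_r$. For this, write $f_r=(f*\chi')*\chi_r$, where $\chi'$ is a fixed Schwartz function whose Fourier transform equals $1$ on the supports of all $\hat\chi_r$, $r\ge1$.

If $m_j>m$, then $\nabla_jf_r$ converges as $r\to\infty$, with error at most $Cr^{m-m_j}\rho_r$. The limit is bounded by $C\rho_1$, and its Fourier transform is supported at $0$. So it is a constant $\lambda_j$ with $|\lambda_j|\le C$. If $m_j=m$, put $\lambda_j=0$. In both cases $|\nabla_jf_r-\lambda_j|\le Cr^{m-m_j}\rho_r$. Let $\lambda v=\sum\lambda_jv_j$. Integrate along the segment from $0$ to $v$, using $|v_j|\le r^{m_j}$, and add the bound for $f-f_r$.
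\end{proof}

We shall verify (\ref{LPh}) by means of the following remark. Put $\Delta_zf(v)=f(v+z)-f(v)$. If $\hat\kappa\in C_c^\infty$ and $e^{i\zeta(z)}\ne1$ on its support, then
\begin{equation}\label{divide}
f*\kappa=(\Delta_zf)*\kappa_z,\qquad\text{where }\ \hat\kappa_z(\zeta)=\frac{\hat\kappa(\zeta)}{e^{i\zeta(z)}-1}.
\end{equation}
The next lemma is a finite difference estimate of Korn type; compare \cite{Sm}.

\begin{lemma}\label{korn}
Let $0\le\sigma\le1/(4n)$. Let $\phi:A\to A$ be Borel with $\phi(0)=0$, and suppose that for all $s\in\R$ and $v,v'\in A$,
\begin{equation}\label{kh}
|e^{-sN}(\phi(v')-\phi(v))|\le C(2+|s|+|v|+|v'|)^\sigma\big(|e^{-sN}(v'-v)|+(1+|s|)^n\big).
\end{equation}
Then there is a linear map $M:A\to A$ with $|M|\le C$ such that, for $1\le j\le n$,
\begin{equation}\label{kc}
|(\phi(w)-Mw)_j|\le Cr^{j+2n\sigma}\qquad\text{whenever }r\ge1\text{ and }|D_r^{-1}w|\le1 .
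\end{equation}
\end{lemma}

\begin{proof}
Put $T=\delta_r^{-1}\circ\phi\circ D_r$ and $\lambda_s(v)=(e^{-sN}v)_n$. We have $D_r\gamma(s)=r^n\gamma(rs)$ and $\lambda_s\circ\delta_r^{-1}=r^{-n}\lambda_{rs}$. So (\ref{kh}), with $rs$ in place of $s$, gives
$$|\Delta_{t\gamma(s)}(\lambda_s\circ T)(v)|\le Cr^{2n\sigma}(1+|v|)^\sigma\qquad(s\in[0,1],\ t\in K,\ |t|\le1).$$
Let $\zeta_0\in A^*$ be nonzero. For some $t\in K$, the polynomial $s\mapsto\zeta_0(t\gamma(s))$ on $\R$ is nonzero. Choose distinct $s_1,\dots,s_n\in[0,1]$ that are not roots. After multiplying $t$ by a small positive number, we have $|t|\le1$, and $e^{i\zeta(t\gamma(s_k))}\ne1$ for all $k$ and all $\zeta$ in a neighborhood $W$ of $\zeta_0$.

The functionals $\lambda_{s_1},\dots,\lambda_{s_n}$ form a basis of the $K$-dual of $A$, by the Vandermonde determinant. Hence (\ref{divide}) gives $|(T*\kappa)(v)|\le C_\kappa r^{2n\sigma}(1+|v|)^\sigma$ whenever $\hat\kappa\in C_c^\infty(W)$. Now apply Lemma \ref{LP} to $f=\phi_j$, with $E_r=D_r$ and $m=j$.
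\end{proof}

\subsection{The cosets of $A$ are coarsely preserved}

Let $F\in\Q(1)$ and let $\alpha$ be given by Lemma \ref{qi}. Compose $F$ on the left with some $\delta_a$, $|a|\approx1$, and if necessary with complex conjugation, so that $\alpha$ becomes the identity. We keep this normalization through Proposition \ref{form}. For $g=(x,v)$ put
\begin{equation}\label{phig}
\phi^g(w)=e^{-\xi(g)N}\big(V(x,v+e^{xN}w)-V(g)\big).
\end{equation}
This is the $A$-component of $F(g)^{-1}F(g\cdot(0,w))$.

\begin{lemma}\label{height}
We have $|\xi(x,v)-x|\le C$ for all $(x,v)\in G$.
\end{lemma}

\begin{proof}
Up to a dilation with ratio $\approx1$, the map $h\mapsto F(g)^{-1}F(gh)$ belongs to $\Q(1)$. The similarity that Lemma \ref{qi} attaches to this map is again the identity, because $\xi(x+s,v)=s+o(|s|)$ as $s\to\infty$. By (\ref{three}), each $\phi^g$ therefore satisfies (\ref{kh}) with $\sigma=1/(4n)$, uniformly in $g$. Let $M^g$ be given by Lemma \ref{korn}. Take $r=(1+|w|)^{1/n}$ in (\ref{kc}). Since $2+\frac12<n$, we find that
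$$(M^gw)_j=\lim_{t\to+\infty}\phi^g_j(tw)/t\qquad\text{for }j=1,2 .$$

The points $(x,v+v')$ and $(0,v')$ are at distance $\|g\|$ for every $v'$. For fixed $g$ and $w$, (\ref{diff}) and Lemma \ref{subpoly} thus give
\begin{equation}\label{change}
\phi^g(tw)=e^{-\xi(g)N}\phi^o(te^{xN}w)+o(t)\qquad(t\to+\infty).
\end{equation}
So $M^ge_1$ and $e^{-\xi(g)N}M^o\gamma(x)$ have the same first two coordinates. Let $p(x)$ and $q(x)$ be the first two coordinates of $M^o\gamma(x)$. Then
$$|p(x)|\le C,\qquad|q(x)-\xi(x,v)p(x)|\le C\qquad\text{for all }(x,v).$$
Hence the polynomial $p$ is a constant $c$. By Lemmas \ref{compact}(3) and \ref{qi},
\begin{equation}\label{cnonzero}
c=\lim_{t\to+\infty}V_1(0,te_1)/t\quad\text{satisfies}\quad|c|\approx1 .
\end{equation}
Thus $|\xi(x,v)-q(x)/c|\le C$. The polynomial $q(x)/c-x$ is $o(|x|)$, so it is constant. The constant is bounded by $C$ because $\xi(o)=0$.
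\end{proof}

If an invertible linear map $M$ of $A$ commutes with all $xN$, $x\in K$, then $\Phi_M(x,v)=(x,Mv)$ is an automorphism of $G$.

\begin{proposition}\label{form}
The map $F$ is within distance $C$ of $\Phi_M\circ S_\psi$, where $\psi$ is admissible with constant $C$ and $M=c\,e^{bN}(1+E)$. Here $|c|\approx1$ and $|b|,|E|\le C$, the linear map $E$ commutes with all $xN$, and $(Ew)_j$ depends only on $w_1,\dots,w_{j-2}$.
\end{proposition}

\begin{proof}
By Lemma \ref{height}, we may replace $F$ by $(x,v)\mapsto(x,V(x,v))$, which lies within distance $C$ of it. Define $\phi^g$ by (\ref{phig}) for this new map. The argument for (\ref{three}) now gives (\ref{kh}) with $\sigma=0$, and (\ref{change}) still holds. Let $M^g$ be given by Lemma \ref{korn} with $\sigma=0$, and put $M=M^o$.

As $t\to+\infty$, the least $r\geq 1$ with $|D_r^{-1}(tw)|\le1$ satisfies $r^n\le Ct|w_1|+o(t)$. So by (\ref{kc}), every limit point of $\phi^g(tw)/t-M^gw$ lies in $Ke_n$ and has norm at most $C|w_1|$. The map $e^{xN}$ fixes $Ke_n$ pointwise and does not change first coordinates. By (\ref{change}),
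$$(M^g-e^{-xN}Me^{xN})w\ \text{ lies in }Ke_n\text{ and has norm at most }C|w_1| .$$
Therefore the polynomial $e^{-xN}Me^{xN}$ is bounded, and so it equals $M$. Since $|w_1|\le r^n$ in (\ref{kc}), that estimate holds for every $\phi^g$ with the same map $M$.

The map $M$ satisfies (\ref{Mform}) with $a=1$. So it is the sum of a polynomial in $N$ with coefficients in $K$ and a map into $Ke_n$ that vanishes on $NA$. The constant term of the polynomial is the number $c$ of (\ref{cnonzero}). As $n\ge3$, this gives the stated form of $M$. In particular $M$ and $M^{-1}$ are bounded and lower triangular, so $\Phi_M$ is a quasi-isometry with constants $C$.

Write $\Phi_M^{-1}F(x,v)=(x,v+U(x,v))$ and put $u=e^{-xN}U$. Then $\Phi_M^{-1}F(g)=g\cdot(0,u(g))$, and $u(g\cdot(0,w))-u(g)=M^{-1}(\phi^g(w)-Mw)$. By (\ref{kc}), the function $u_n$ satisfies (A2). Since $\Phi_M^{-1}F$ is coarsely Lipschitz, (\ref{diff}) gives
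$$|e^{-xN}(U(gh)-U(g))|\le C\qquad\text{for }g=(x,v)\text{ and }\|h\|\le1 .$$
Let $\tilde U(g)=\int_GU(gh)\kappa(h)\,dh$, where $\kappa$ is smooth, is supported in the unit ball, and has integral $1$. Then $\tilde U$ is smooth and $e^{-xN}(\tilde U-U)$ is bounded. A left invariant derivative of $\tilde U$ of positive order is given by the same formula with a kernel of integral $0$. So it is also bounded after multiplication by $e^{-xN}$.

Put $\psi=(e^{-xN}\tilde U)_n$ and $u_0=0$. By the Leibniz rule, $(-\partial)^k\psi-u_{n-k}$ is bounded for $0\le k\le n$. When $K=\C$, so is $\bar\partial\partial^k\psi$. Hence $\psi$ is admissible, and $S_\psi$ is within distance $C$ of $\Phi_M^{-1}F$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thA}}

\begin{lemma}\label{converse}
Let $\psi$ be admissible and let $u$ be as in (\ref{shear}). Then
\begin{align}
\|u(g\cdot(s,0))-e^{-sN}u(g)\|&\le C(1+|s|),\label{u1}\\
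\|u(g\cdot(0,w))-u(g)\|&\le C(1+\|w\|)^{n/(2n-1)},\label{u2}
\end{align}
and $S_\psi$ is a quasi-isometric embedding.
\end{lemma}

\begin{proof}
By (A1), $\partial u+Nu$ is bounded, and so is $\bar\partial u$ when $K=\C$. Integrating the derivative of $t\mapsto e^{(t-1)sN}u(g\cdot(ts,0))$ over $[0,1]$ gives (\ref{u1}).

Put $r=(1+\|w\|)^{n/(2n-1)}$. Since $j/(n+j-1)\le n/(2n-1)$ for $j\le n$, we have $|w_j|\le r^{n+j-1}$. For $|s|\le r$, the coordinates of $e^{-sN}w$ obey the same bounds up to a constant. As $(0,w)(s,0)=(s,0)(0,e^{-sN}w)$, condition (A2) gives
$$|\psi(g\cdot(0,w)(s,0))-\psi(g\cdot(s,0))|\le Cr^n .$$
Let $z=u(g\cdot(0,w))-u(g)$. Since $\psi=u_n$, (\ref{u1}) now gives $|(e^{-sN}z)_n|\le Cr^n$ for $|s|\le r$. The coefficient of $s^{n-j}$ in this polynomial is $\pm z_j/(n-j)!$. So $|z_j|\le Cr^j$, which is (\ref{u2}).

Let $h=g\cdot(s,0)(0,w)$. Then $S_\psi(g)^{-1}S_\psi(h)=(s,0)(0,w+w')$, where $w'=u(h)-e^{-sN}u(g)$. By (\ref{u1}) and (\ref{u2}), $\|w'\|\le C(1+|s|)+\|w\|/2$. Hence $1+|s|+\|w+w'\|\approx1+|s|+\|w\|$, as required.
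\end{proof}

We can now prove Theorem \ref{thA}. Automorphisms are quasi-isometries, and quasi-isometric embeddings are quasisymmetric above some scale. So (2) implies (1), and by Lemma \ref{converse}, (3) implies (1).

Assume (1). We may take $F$ to be Borel. Then $F$ is obtained from $F_{o,\ep}\in\Q(1)$ by composing with dilations and a left translation. Lemma \ref{qi} gives (2), and Lemma \ref{height} gives the last assertion of the theorem. A left translation is at bounded distance from an inner automorphism. Conjugating $S_\psi$ by $\delta_\ep$ gives the shear of the admissible function $\ep^n\psi\circ\delta_\ep^{-1}$. So Proposition \ref{form} gives (3). \qed

\section{Approximation by quasiconformal maps}\label{sapprox}

In this section we prove Theorem \ref{thB}. We first approximate the shears, and then show that the rates are attained.

\subsection{The real case}

\begin{lemma}\label{real}
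Let $K=\R$ and let $\psi$ be admissible. There is a standard map $F_0$ such that $d(S_\psi(g),F_0(g))\le C\omega(2+\|g\|)$.
\end{lemma}

\begin{proof}
Put $\psi_0(x)=\psi(x,0)$. By (A1), $F_0=S_{\psi_0}$ is standard. For $g=(x,0)(0,w)$ we have $d(S_\psi(g),F_0(g))\approx\|u(g)-u(x,0)\|$ and $\|w\|\le C\|g\|$. Now use (\ref{u2}).
\end{proof}

\subsection{The complex case}

Here the bound on $\bar\partial\psi$ forces an improvement of (A2).

\begin{lemma}\label{cfiber}
Let $K=\C$ and let $\psi$ be admissible. Then $|\psi(g\cdot(0,w))-\psi(g)|\le C(1+\|w\|)$.
\end{lemma}

\begin{proof}
Admissibility is invariant under left translations, so we may take $g=o$. For $r\ge1$ put $\Psi=r^{-1}\psi\circ\delta_r$. Then $|\bar\partial\Psi|\le C$. By (A2) with $j=1$, we also have $|\Delta_{t\gamma(x)}\Psi(x,\cdot)|\le C$ for $|t|\le1$.

Let $\zeta_0\in A^*$ be nonzero, and write $\zeta_0=\operatorname{Re}\theta$ with $\theta$ complex linear. Choose a circle $\Sigma$ about $0$, of radius between $1$ and $2$, on which the nonzero holomorphic polynomial $\theta(\gamma(x))$ does not vanish. Choose $0<t_0\le1$ such that $t(x)=t_0/\theta(\gamma(x))$ has modulus at most $1$ on $\Sigma$. For $\zeta$ in a small neighborhood $W$ of $\zeta_0$, we have $\zeta(t(x)\gamma(x))\in[t_0/2,2t_0]$ for all $x\in\Sigma$. If $\hat\kappa\in C_c^\infty(W)$, then (\ref{divide}) gives $|\Psi(x,\cdot)*\kappa|\le C_\kappa$, uniformly for $x\in\Sigma$.

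By the Cauchy--Pompeiu formula, $\Psi(0,v)$ differs by at most $C$ from the mean of $\Psi(\cdot,v)$ over $\Sigma$. Hence $|\Psi(0,\cdot)*\kappa|\le C_\kappa$. Apply Lemma \ref{LP} to $f=\psi(0,\cdot)$, with $E_r=\delta_r$, $m=1$ and $\sigma=0$. We get
$$|\psi(0,w)-\psi(o)-\lambda w|\le C(1+\|w\|),\qquad|\lambda|\le C.$$
By (A2), $\lambda$ vanishes on $Ke_j$ for $j\ge2$. The lemma follows.
\end{proof}

\begin{lemma}\label{complex}
Lemma \ref{real} also holds for $K=\C$.
\end{lemma}

\begin{proof}
For $g\in G$, $k\ge0$ and $\rho>0$ put
$$a_k(g,\rho)=\frac1{2\pi i}\oint_{|x|=\rho}\psi(g\cdot(x,0))\,x^{-k-1}\,dx .$$
By Stokes' theorem and (A1),
\begin{equation}\label{ak}
|a_k(g,\rho')-a_k(g,\rho)|\le C\int_\rho^{\rho'}t^{-k}\,dt\qquad(\rho\le\rho').
\end{equation}
The last coordinate of (\ref{u1}) reads
\begin{equation}\label{taylor}
\Big|\psi(g\cdot(x,0))-\sum_{k<n}\partial^k\psi(g)\frac{x^k}{k!}\Big|\le C(1+|x|)^n .
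\end{equation}

For $k\ge2$, (\ref{ak}) shows that $a_k(o,\rho)$ converges to a limit $a_k$ as $\rho\to\infty$, with error at most $C\rho^{1-k}$. By (\ref{taylor}), $|a_n|\le C$ and $a_k=0$ for $k>n$. Put
$$P(x)=\psi(o)+a_1(o,1)x+\sum_{k=2}^na_kx^k .$$
Let $r\ge2$ and $|x|\le r$. By the Cauchy--Pompeiu formula, $\psi(x,0)$ differs from $\sum_{k\ge0}a_k(o,2r)x^k$ by at most $Cr$. Compare this series with $P$, using (\ref{ak}). The term $k=1$ contributes at most $Cr\log r$, and all other terms together at most $Cr$. So $|\psi(x,0)-P(x)|\le Cr\log r$.

The function $\psi_1=\psi-P$ is admissible with constant $C$. By Lemma \ref{cfiber}, $|\psi_1(g)|\le Cr\log r$ for $\|g\|\le2r$. Let $\|g\|\le r$ and $1\le k<n$, and form the numbers $a_k(g,\rho)$ with $\psi_1$ in place of $\psi$. Then $|a_k(g,r)|\le C\log r$. By (\ref{ak}), $|a_k(g,1)|\le C\log r$, and by (\ref{taylor}), $|\partial^k\psi_1(g)|\le C\log r$. Therefore
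$$d(S_\psi(g),S_P(g))\le C(r\log r)^{1/n}\qquad\text{for }\|g\|\le r .$$
Finally, $S_P$ has the form $(x,v)\mapsto\big(x,\ v+v^0+b\int_0^x\gamma(s)\,ds\big)$ with $v^0\in A$ and $b\in\C$. This is a graded automorphism followed by a left translation, so it is standard.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}\label{sharp}

\emph{The estimates.} We may take $F$ to be Borel and pass to $F_{o,\ep}$. After composing with a similarity of $G$ of ratio $\approx1$, we may assume that $F$ is as in Proposition \ref{form}. Then (\ref{rate1}) follows from Lemmas \ref{real} and \ref{complex}, with $\Phi=\Phi_M$.

For $h=(x,0)(0,w)$ we have $h^{-1}\Phi_{1+E}(h)=(0,Ew)$, and $\|Ew\|\le C(1+\|h\|)^{(n-2)/n}$. The automorphism $\Phi_{ce^{bN}}$ is within distance $|b|$ of the standard map $T(x,v)=(b,0)(x,cv)$. Also $\|F_0(g)\|\le C(1+\|g\|)$ by (\ref{rate1}). So (\ref{rate2}) holds with $F_1=T\circ F_0$.

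\medskip
\emph{Sharpness of (\ref{rate1}) for $K=\R$.} The maps $(x,v)\mapsto(rx,D_rv)$, $r>0$, are automorphisms. With respect to them, $\partial$ has degree $1$, and the left invariant vector field $Y_j$ determined by $e_j$ has degree $n+j-1$. Let $\psi$ be a smooth positive function that is homogeneous of degree $n$ outside a compact set. Then $\partial^n\psi$ and $Y_j(\psi^{(n+j-1)/n})$ are homogeneous of degree $0$ outside a compact set, so they are bounded. Since $t\mapsto t^{n/(n+j-1)}$ is subadditive, $\psi$ is admissible.

For large $t>0$ let $g_t=(0,te_n)$. Then $\|g_t\|\approx t^{1/n}$ and $\psi(g_t)=\mu t^{n/(2n-1)}$ for some $\mu>0$. If $\Phi$ is an automorphism and $F_0$ is standard, then $\Phi(F_0(g_t))=g_0\cdot(0,\mu'te_n)$ for some fixed $g_0\in G$ and $\mu'\in\R$. So the last coordinate of $S_\psi(g_t)^{-1}\Phi(F_0(g_t))$ is
$$(\mu'-1)t-\mu t^{n/(2n-1)}+O(1).$$
Whatever $\mu'$ is, the distance between the two points is eventually at least a positive multiple of $t^{1/(2n-1)}\approx\|g_t\|^{n/(2n-1)}$.

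The same example answers \cite[Question 4.2]{X2}. A homogeneous function can be prescribed freely near $(0,e_n)$ on the hyperplane $v_n=1$, so we may arrange that $\partial^{n-1}\psi(g_t)\ne0$ for large $t$. The coordinate $v_1$ of $S_\psi(g_t)$ is then a nonzero multiple of $t^{1/(2n-1)}$. But $v_1$ is a Lipschitz homomorphism that vanishes on $[G,G]$. So the quasi-isometry $S_\psi$ does not send the center into a bounded neighborhood of any coset of $[G,G]$. The asymptotic cone of $G$ is $G$ itself, which has no nontrivial direct product decomposition because its center is one-dimensional.

\medskip
\emph{Sharpness of (\ref{rate1}) for $K=\C$.} Let $\psi(x,v)=x\log(1+|x|^2)$. The function $\bar\partial\psi=x^2/(1+|x|^2)$ is bounded, and so are all derivatives of $\psi$ of order at least two. Hence $\psi$ is admissible. Every map $\Phi\circ F_0$ is now polynomial. So for $g=(t,0)$ with $t>0$, the last coordinate of $S_\psi(g)^{-1}\Phi(F_0(g))$ is a polynomial in $t$ minus $t\log(1+t^2)$. Its modulus is at least $t\log t$ for large $t$.

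\medskip
\emph{Sharpness of (\ref{rate2}).} The examples above show that the term $\omega(r)$ is needed. For the other term let $F=\Phi_{1+N^2}$, and let $F_1$ be any standard map. For $v$ with real coordinates, (\ref{std}) gives
$$F(0,v)^{-1}F_1(0,v)=\big(b,\ (c\,e^{bN}\delta_a-1-N^2)v+U(0)\big).$$
If $b\ne0$ take $v=r^{n-1}e_{n-1}$, and if $b=0$ take $v=r^{n-2}e_{n-2}$. In both cases $\|(0,v)\|\approx r$, and for large $r$ the modulus of the last coordinate is at least a positive multiple of $r^{n-2}$. So $d(F(0,v),F_1(0,v))$ is at least a positive multiple of $r^{(n-2)/n}$. \qed

\end{document}
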